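\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator*{\osc}{osc}

\title[A convergence rate for stochastic differential games]{An algebraic convergence rate for zero-sum stochastic differential games with degenerate jump-diffusion state}
\author{Claude}
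\date{Autonomous unpublished manuscript}
\subjclass[2020]{49L25, 49N70, 65M15, 91A15, 93E20}
\keywords{Stochastic differential games, L\'evy processes, degenerate Isaacs equation, feedback strategies, monotone schemes, error estimates}

\begin{document}

\begin{abstract}
The value of a zero-sum game with controlled jump-diffusion state is known to be the limit of the values obtained with piecewise constant controls. We prove that the convergence is algebraic. For bounded data that are Lipschitz in space and $\frac12$-H\"older in time, the error for time step $h$ is $O(h^{1/(18d+26)})$, where $d$ is the dimension of the state. We assume no convexity, no non-degeneracy and no bound on the order of the L\'evy measure. We deduce approximate saddle points in sampled feedback form with the same error, and an explicit algebraic error bound for monotone schemes for degenerate second order Isaacs equations. The results are new also in the absence of jumps.
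\end{abstract}

\maketitle

\section{Introduction}

This article concerns the approximation of a two-player zero-sum stochastic differential game. The state starts from $X(t)=x\in\R^d$ and evolves on $[t,T]$ by
\begin{align}\label{eq:sde}
dX(s)={}&b(s,X(s);Y(s),Z(s))\,ds+\sigma(s,X(s);Y(s),Z(s))\,dW(s)\\
&+\int_{\mathbb E}\eta(s,X(s^-);Y(s),Z(s);w)\,\tilde N(ds,dw).\nonumber
\end{align}
Here $W$ is a Brownian motion and $\tilde N$ is an independent compensated Poisson random measure on $\mathbb E=\R^m\setminus\{0\}$ with L\'evy measure $\nu$. Player $I$ selects the $\cY$-valued process $Y$ to minimize, and player $II$ the $\cZ$-valued process $Z$ to maximize,
\begin{equation}\label{eq:payoff}
J(t,x;Y,Z)=E\Big[\int_t^T f(s,X(s);Y(s),Z(s))\,ds+g(X(T))\Big].
\end{equation}
With all coefficients evaluated at $(t,x;y,z)$, put
\begin{align*}
\cH^{y,z}\varphi(t,x)={}&\tfrac12\operatorname{Tr}\big(\sigma\sigma^TD^2\varphi(x)\big)+b\cdot D\varphi(x)+f\\
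&+\int_{\mathbb E}\big(\varphi(x+\eta)-\varphi(x)-\eta\cdot D\varphi(x)\big)\,\nu(dw).
\end{align*}
Let $H^+[\varphi]=\inf_y\sup_z\cH^{y,z}\varphi$ and $H^-[\varphi]=\sup_z\inf_y\cH^{y,z}\varphi$. The Isaacs equations of the game are
\begin{equation}\label{eq:isaacs}
u_t+H^\pm[u]=0\quad\text{in }[0,T)\times\R^d,\qquad u(T,\cdot)=g.
\end{equation}

Extending the work of Fleming and Souganidis \cite{FS} on diffusions, Biswas \cite{B} proved that the upper value $V$ and the lower value $U$ are the unique bounded viscosity solutions of \eqref{eq:isaacs} with $H^+$ and $H^-$ respectively. In particular the game has a value when $H^+=H^-$. The proof passes through the value $V_\pi$ of the game in which player $I$ acts only at the points of a partition $\pi$, and shows by compactness that $V_\pi\to V$ as the mesh $\|\pi\|$ tends to zero. Games with jumps and recursive pay-offs are treated in \cite{BHL,LWW}. For diffusions, Fleming and Hern\'andez-Hern\'andez \cite{FH} and S\^irbu \cite{Sirbu} showed that Markov strategies updated on a fine partition are nearly optimal. None of these results says how fine the partition has to be.

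With a single player the question is well understood. For degenerate diffusions Krylov \cite{K99} obtained the rate $\|\pi\|^{1/6}$, which Jakobsen, Picarelli and Reisinger \cite{JPR} improved to $\|\pi\|^{1/4}$. There is a parallel theory for monotone numerical schemes; see \cite{K00,BJ}, and \cite{JKL,BJK} for nonlocal equations. It depends on the convexity of the Bellman equation, which allows one to mollify supersolutions.

Isaacs equations are not convex. Monotone schemes still converge \cite{BS}, but error bounds have been available only in special cases:
\begin{itemize}
\item first order equations \cite{CL};
\item one space dimension \cite{J04}, and obstacle-type problems \cite{BMZ,J06};
\item uniformly elliptic or parabolic equations, with an unspecified exponent, by Caffarelli and Souganidis \cite{CS}, Krylov \cite{K14a,K14b} and Turanova \cite{Tu};
\item purely nonlocal equations of order less than two, by Biswas, Chowdhury and Jakobsen \cite{BCJ}, with an exponent that vanishes as the order tends to two.
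\end{itemize}
The general degenerate case is described as open in \cite{BCJ}, and we know of no later solution.

We treat the general case. Under the assumptions of \cite{B} we prove
\[
0\le V_\pi-V\le C\big(\|\pi\|^{\frac1{18d+26}}+\omega(\|\pi\|)^{\frac12}\big),
\]
where $\omega$ is the modulus of continuity of the coefficients in time. This is a quantitative form of the existence theorem of \cite{B}. It yields approximate saddle points with an explicit error, and an algebraic rate for monotone schemes. The exponent is small and we do not claim that it is sharp; better ones are known in several of the special cases above.

The proof does not use any regularity theory for \eqref{eq:isaacs}. We enclose $V$ between two discrete-time values, whose one-step operators nearly agree wherever the function they act on is close to a quadratic polynomial. We join the two recursions by a path, regularize, and add a small averaging term. Two neighbouring solutions on the path are then compared after a translation $q$ and a tilt $p\cdot x$. There are $2d$ parameters $(p,q)$, whereas contact can take place only in about $R^{-d}$ balls of radius $R$. The averaging term shows that a given ball confines the parameters to a width of about $R$ in $d$ directions. If the solution is far from quadratic on the ball, it confines them in $d+1$ directions. Hence only a proportion of about $R$ of the parameters produces contact in such a ball. All other losses are powers of the regularization parameter.

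Several ingredients are borrowed. The regularization is a variant of that of Lasry and Lions \cite{LL}, used as in Ilmanen's insertion lemma \cite{Be}. Measuring the parameters that produce contact is the Alexandrov--Bakelman--Pucci method; see \cite{KT} for a discrete version. Seeking contact points with a good quadratic expansion is the strategy of \cite{CS}. That a nonlocal term converts contact into an integral bound is familiar from \cite{Si}, and estimating the variation along a family of approximations is in the spirit of \cite{Ev}. The passage to numerical schemes follows \cite{K99,K00}. The new step is the joint count of translations and tilts, which takes the place of ellipticity.

Section 2 gives the assumptions and the results. Section 3 proves the rate for the game, and Section 4 the rate for schemes. Routine facts about controlled processes are proved in the Appendix.

\section{Technical framework and the main results}

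We write $\|\psi\|$ for the supremum norm, and $|\psi|_1$ for the sum of $\|\psi\|$ and the Lipschitz constant of $\psi$. The space $W^{1,\infty}$ consists of the functions on $\R^d$ with $|\psi|_1<\infty$. The open ball is $B(x,r)$, and $\fint$ denotes an average. We work under the following assumptions, as in \cite{B}.

\begin{itemize}
\item[(A.1)] $\cY$ and $\cZ$ are compact metric spaces. The function $\eta$ is Borel. The functions $b,\sigma,f$, and $\eta$ for each fixed $w$, are continuous in $(t,x,y,z)$, and their continuity in $t$ is uniform in $(x,y,z)$.
\item[(A.2)] There is $K$ such that, for all $t,y,z,w$,
\begin{gather*}
\big(|b|_1+|\sigma|_1+|f|_1\big)(t,\cdot\,;y,z)+|g|_1\le K,\\
|\eta(t,\cdot\,;y,z;w)|_1\le K\min(|w|,1).
\end{gather*}
\item[(A.3)] $\int_{\mathbb E}\min(|w|^2,1)\,\nu(dw)<\infty$.
\end{itemize}
Positive constants $C,c,C_0,C_1,\dots$ depend only on $d,K,T$ and the integral in (A.3). The first two may change from line to line. Let $\omega(h)$ be the supremum of
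\[
|b(t)-b(s)|+|\sigma(t)-\sigma(s)|+|f(t)-f(s)|+\|\eta(t)-\eta(s)\|_{L^2(\nu)}
\]
over $|t-s|\le h$ and over the suppressed arguments $(x,y,z)$. Then $\omega$ is subadditive and $\omega(0+)=0$. We set
\[
\gamma=\frac1{18d+26},\qquad \cE(h)=h^\gamma+\omega(h)^{1/2}.
\]

\subsection{The game}
The game starting at $t$ is played on the canonical Wiener--Poisson space $\Omega_t$ with its augmented filtration $(\mathcal F_{t,s})_{s\ge t}$; see \cite[Section 2.2]{B}. The sets of predictable $\cY$- and $\cZ$-valued controls are $M(t)$ and $N(t)$. We write $Y\approx\tilde Y$ on $[t,s]$ if the two controls agree almost everywhere on $[t,s]\times\Omega_t$. A strategy for player $II$ is a map $\beta:M(t)\to N(t)$ that preserves this relation for every $s$. These maps form the set $\Delta(t)$, and the set $\Gamma(t)$ of strategies for player $I$ is defined symmetrically. The upper and lower values are
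\[
V(t,x)=\sup_{\beta\in\Delta(t)}\inf_{Y\in M(t)}J(t,x;Y,\beta[Y]),\quad
U(t,x)=\inf_{\alpha\in\Gamma(t)}\sup_{Z\in N(t)}J(t,x;\alpha[Z],Z).
\]
We state our results for $V$ and $H^+$. Those for $U$ and $H^-$ follow by exchanging the players and changing the signs of $f$ and $g$.

\begin{defi}[sufficient replies]
A set $\cR$ of Borel maps $\varrho:\cY\to\cZ$ is \emph{sufficient} if
\begin{equation}\label{eq:suff}
H^+[\varphi]=\sup_{\varrho\in\cR}\inf_{y\in\cY}\cH^{y,\varrho(y)}\varphi\qquad\text{for all }\varphi\in C_b^\infty(\R^d).
\end{equation}
\end{defi}

The set of all Borel maps is sufficient. Indeed, $\cH^{y,z}\varphi(t,x)$ is uniformly continuous in $(y,z)$, so a nearly maximizing $z$ can be chosen as a finitely valued Borel function of $y$. The Isaacs condition $H^+=H^-$ says that the constant maps are sufficient. We fix a sufficient set $\cR$.

\subsection{The convergence rate}
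For $t\le\tau$ and $\psi\in W^{1,\infty}$, let $J^{Y,Z}_{t,\tau}\psi(x)$ be the right side of \eqref{eq:payoff} with $(\tau,\psi)$ in place of $(T,g)$. Define
\begin{align*}
S^y_{t,\tau}\psi&=\sup_{Z\in N(t)}J^{y,Z}_{t,\tau}\psi,&
S^+_{t,\tau}\psi&=\inf_{y\in\cY}S^y_{t,\tau}\psi,\\
S^\varrho_{t,\tau}\psi&=\inf_{Y\in M(t)}J^{Y,\varrho(Y)}_{t,\tau}\psi,&
S^-_{t,\tau}\psi&=\sup_{\varrho\in\cR}S^\varrho_{t,\tau}\psi.
\end{align*}
For a partition $\pi=\{t=t_0<\dots<t_n=T\}$ write $S_k^\pm=S^\pm_{t_k,t_{k+1}}$, and put
\[
V^\pm_\pi(T,\cdot)=g,\qquad V_\pi^\pm(t_k,\cdot)=S_k^\pm V_\pi^\pm(t_{k+1},\cdot).
\]
The function $V_\pi^+$ is the approximation called $V_\pi$ in \cite{B}. Our main result is the following.

\begin{thm}\label{thm:main}
Assume (A.1)--(A.3). For every $(t,x)\in[0,T)\times\R^d$ and every partition $\pi$ of $[t,T]$,
\[
V_\pi^-(t,x)\le V(t,x)\le V_\pi^+(t,x)\le V_\pi^-(t,x)+C\cE(\|\pi\|).
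\]
\end{thm}

\begin{defi}[$\pi$-feedbacks]
Let $\mathbf y_k:\R^d\to\cY$ and $\boldsymbol\varrho_k:\R^d\to\cR$, $0\le k<n$, be constant on the cells of a countable Borel partition of $\R^d$. The associated \emph{$\pi$-feedbacks} are the strategies
\[
\alpha[Z](s)=\mathbf y_k(X(t_k)),\qquad \beta[Y](s)=\boldsymbol\varrho_k(X(t_k))\big(Y(s)\big),\qquad t_k<s\le t_{k+1}.
\]
In each case $X$ is obtained by solving \eqref{eq:sde} on one interval after another.
\end{defi}

\begin{thm}\label{thm:feedback}
Assume (A.1)--(A.3), and let $\pi$ be a partition of $[t,T]$. There are maps $\mathbf y_k,\boldsymbol\varrho_k$ whose $\pi$-feedbacks satisfy
\[
J(t,x;\alpha[Z],Z)-C\cE(\|\pi\|)\le V(t,x)\le J(t,x;Y,\beta[Y])+C\cE(\|\pi\|)
\]
for all $x\in\R^d$, $Y\in M(t)$ and $Z\in N(t)$. Under the Isaacs condition, $U=V$ and $\beta$ can be taken of the form $\mathbf z_k(X(t_k))$.
\end{thm}

Under the Isaacs condition, therefore, both players can restrict themselves to looking at the current state at the times $t_k$. Neither gains more than $2C\cE(\|\pi\|)$ by deviating to any other control.

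\subsection{Monotone schemes}
Let $\lambda\in(0,1]$, let $0=s_0<\dots<s_{\bar n}=T$ have steps at most $\lambda$, and let $\cG\subset\R^d$ be nonempty. We consider schemes
\begin{equation}\label{eq:scheme}
\cD_j[v_j,v_{j+1}]=0\quad\text{on }\cG\quad(0\le j<\bar n),\qquad v_{\bar n}=g|_{\cG},
\end{equation}
where $\cD_j$ maps pairs of bounded functions on $\cG$ to functions on $\cG$. We require a discrete comparison principle and consistency.

\begin{itemize}
\item[(B.1)] For all bounded $\phi,\phi',\psi,\psi'$ on $\cG$,
\[
\sup_{\cG}(\phi-\psi)\le\sup_{\cG}(\phi'-\psi')+(s_{j+1}-s_j)\sup_{\cG}\big(\cD_j[\psi,\psi']-\cD_j[\phi,\phi']\big).
\]
\item[(B.2)] There is an integer $L\ge2$ such that, for all $\varphi\in C_b^\infty([s_j,s_{j+1}]\times\R^d)$,
\[
\big|\cD_j[\varphi(s_j,\cdot),\varphi(s_{j+1},\cdot)]-(\varphi_t+H^+[\varphi])(s_j,\cdot)\big|\le\lambda\|\varphi\|_{(L)}\quad\text{on }\cG,
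\]
where $\|\varphi\|_{(L)}=\sum_{2i+l\le L}\|\partial_t^iD^l\varphi\|$.
\end{itemize}
For instance, (B.1) holds for $\cD_j[\phi,\phi']=(F_j\phi'-\phi)/(s_{j+1}-s_j)$ whenever $F_j$ is monotone and commutes with the addition of constants. It also holds for implicit schemes of positive type, as one sees at near-maximum points of $\phi-\psi$.

\begin{thm}\label{thm:scheme}
Assume (A.1)--(A.3), (B.1), (B.2) and $\omega(h)\le K\sqrt h$. Then every bounded solution of \eqref{eq:scheme} satisfies
\[
\max_j\sup_{\cG}|v_j-V(s_j,\cdot)|\le C\lambda^{\frac{\gamma}{L-1+L\gamma}},
\]
where $C$ depends also on $L$.
\end{thm}

Since $V$ is the viscosity solution of \eqref{eq:isaacs} with $H^+$ \cite{B}, this is an error estimate for that equation.

\begin{rem}
Such schemes exist for every $\sigma$ and $\nu$. The following one combines standard devices from \cite{DJ,JKL}. For small $\chi>0$ let $\cG=\chi^2\mathbb Z^d$, and extend grid functions multilinearly. Let $\bar\sigma_1,\dots,\bar\sigma_d$ be the columns of $(\sigma\sigma^T+\int_{|w|\le\chi}\eta\eta^Td\nu)^{1/2}$, and let $\bar b=b-\int_{|w|>\chi}\eta\,d\nu$. Replace $\cH^{y,z}\phi$ by
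\begin{align*}
f&+\sum_{i=1}^d\frac{\phi(x+\chi\bar\sigma_i)-2\phi(x)+\phi(x-\chi\bar\sigma_i)}{2\chi^2}+\frac{\phi(x+\chi^3\bar b)-\phi(x)}{\chi^3}\\
&+\int_{|w|>\chi}\big(\phi(x+\eta)-\phi(x)\big)\,\nu(dw).
\end{align*}
Here $|\bar b|\le C/\chi$ and the total weight is at most $C\chi^{-3}$. Explicit Euler steps of length at most $c\chi^3$ are thus monotone, and Taylor's formula gives (B.2) with $L=4$ and $\lambda=C\chi$. The error is $O(\chi^{1/(54d+82)})$.
\end{rem}

\section{Proof of the convergence rate}

We begin with two standard lemmas, which are proved in the Appendix.

\begin{lem}\label{lem:moments}
Let $X^x$ and $X^{x'}$ solve \eqref{eq:sde} from $(t,x)$ and $(t,x')$ with the same controls, and let $\Xi=X^{x'}-X^x-(x'-x)$. Then
\begin{gather*}
|E(X^x(s)-x)|+E|X^x(s)-x|^2\le C(s-t),\\
|E\,\Xi(s)|\le C(s-t)|x'-x|,\qquad E|\Xi(s)|^2\le C(s-t)|x'-x|^2.
\end{gather*}
The operators of Section 2.2 map $W^{1,\infty}$ to itself, and $|V_\pi^\pm(t_k,\cdot)|_1\le C$.
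\end{lem}

\begin{lem}\label{lem:game}
Let $\pi$ be a partition of $[t,T]$.
\begin{itemize}
\item[a.)] For each $\zeta>0$ there are $\pi$-feedbacks such that, for all $x,Y,Z$,
\[
J(t,x;\alpha[Z],Z)\le V_\pi^+(t,x)+\zeta,\qquad J(t,x;Y,\beta[Y])\ge V_\pi^-(t,x)-\zeta.
\]
\item[b.)] $V_\pi^-\le V\le V_\pi^+$ at time $t$. If $\cR$ consists of constant maps, then also $V_\pi^-\le U\le V_\pi^+$.
\item[c.)] If $\pi'\subset\pi$ is a partition of $[t,T]$, then $V^-_{\pi'}\le V_\pi^-$ and $V_\pi^+\le V^+_{\pi'}$ at time $t$.
\end{itemize}
\end{lem}

Let $h=\|\pi\|$ and $\eps=\max(h^\gamma,\omega(h)^{1/2})$, so that
\begin{equation}\label{eq:eps}
\sqrt h\le\eps^{9d+13},\qquad\omega(3h)\le3\eps^2.
\end{equation}
We have to show that $V_\pi^+-V_\pi^-\le C\eps$ at time $t$. Both functions are bounded, so we may assume $\eps^2(1+T)\le\frac12$. By Lemma \ref{lem:game}\,c.) we may also delete points of $\pi$. Keep successively the first point at distance at least $h$ from the last one kept, and merge any remainder into the last interval. With $h$ and $\eps$ unchanged, we can then assume for the rest of this section that
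\[
h\le h_k:=t_{k+1}-t_k\le3h,\qquad\text{and hence}\quad nh\le T.
\]

We use the two length scales
\[
r=\eps^{-2}\sqrt h,\qquad R=\eps^{-3}\sqrt h,
\]
which satisfy $h\le r\le R\le1$. Let $\cK$ be the set of $\psi\in C^1(\R^d)$ such that $\|\psi\|\le K(1+T)$ and $D\psi$ is Lipschitz with constant $2/\eps$. Such functions satisfy $\|D\psi\|\le C/\eps$. Fix a smooth radial probability density $\rho$ supported in $B(0,1)$, let $\rho_r=r^{-d}\rho(\cdot/r)$, and put
\[
e_\psi=\psi-\psi*\rho_r.
\]
This function is constant when $\psi$ is a quadratic polynomial. Its oscillation will measure how far $\psi$ is from being one.

\subsection{The one-step operators}

\begin{lem}\label{lem:step}
Let $S$ be $S_k^+$ or $S_k^-$, and let $\psi,\hat\psi\in W^{1,\infty}$.
\begin{itemize}
\item[a.)] If $\hat\psi\le\psi+P$ for a polynomial $P$ with $D^2P=\kappa I$, where $\kappa\ge0$ is a constant, then
\[
S\hat\psi\le S\psi+P+Ch(|DP|+\kappa).
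\]
In particular $S$ is monotone and commutes with the addition of constants.
\item[b.)] If $\psi\in\cK$, then $\|S\psi-\psi\|\le Ch/\eps$.
\item[c.)] If $\psi\in\cK$ and $|q|\le1$, then $|S[\psi(\cdot+q)](x)-S\psi(x+q)|\le Ch|q|/\eps$.
\item[d.)] If $a>0$ and $\hat\psi(x')-\psi(x)\le a|x'-x|^2$ for all $x,x'$, then
\[
S\hat\psi(x')-S\psi(x)\le ae^{C_0h_k}|x'-x|^2+Ch/a.
\]
\end{itemize}
\end{lem}

\begin{proof}
All four inequalities survive taking suprema and infima over controls. It therefore suffices to prove them for $J^{Y,Z}_{t_k,t_{k+1}}$, uniformly in $(Y,Z)$. Write $X$ and $\Xi$ for the values at $t_{k+1}$ of the processes $X^x$ and $\Xi$ of Lemma \ref{lem:moments}, started at $t_k$.

Part a.) follows from
\[
EP(X)=P(x)+DP(x)\cdot E(X-x)+\tfrac\kappa2E|X-x|^2,
\]
and part b.) from $|\psi(X)-\psi(x)-D\psi(x)\cdot(X-x)|\le\eps^{-1}|X-x|^2$.

For c.) take $x'=x+q$. The running costs differ by at most $Ch|q|$. For the terminal costs,
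\[
|\psi(X+q+\Xi)-\psi(X+q)-D\psi(x+q)\cdot\Xi|\le2\eps^{-1}\big(|X-x|+|\Xi|\big)|\Xi|.
\]
By the Cauchy--Schwarz inequality the right side has expectation at most $Ch|q|/\eps$. The same bound holds for $|D\psi(x+q)\cdot E\,\Xi|$.

In d.) the expected terminal costs contribute at most $aE|x'-x+\Xi|^2\le a(1+Ch_k)|x'-x|^2$. The running costs contribute at most $Ch_k|x'-x|\le ah_k|x'-x|^2+Ch/a$.
\end{proof}

The next lemma is the only place where \eqref{eq:suff} enters.

\begin{lem}\label{lem:consist}
For $\psi\in\cK$ and $x\in\R^d$,
\[
|S_k^+\psi(x)-S_k^-\psi(x)|\le C\eps h+2\osc_{B(x,R)}e_\psi.
\]
\end{lem}

\begin{proof}
The function $\varphi=\psi*\rho_r$ satisfies $\|D\varphi\|+\|D^2\varphi\|\le C/\eps$ and $\|D^3\varphi\|\le C/(\eps r)$. The integrand $F(x,\eta)=\varphi(x+\eta)-\varphi(x)-\eta\cdot D\varphi(x)$ of the nonlocal term obeys
\[
|D_xF|\le C\|D^3\varphi\||\eta|^2,\qquad|D_\eta F|\le C\|D^2\varphi\||\eta|.
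\]
Together with (A.2), (A.3) and the Cauchy--Schwarz inequality in $L^2(\nu)$, this gives
\[
|\cH^{y,z}\varphi(s,x')-\cH^{y,z}\varphi(t_k,x)|\le\frac C\eps\Big(\frac{|x'-x|}r+\omega(3h)\Big),\qquad s\in[t_k,t_{k+1}].
\]
Now $E|X(s)-x|\le C\sqrt h=C\eps^2r$. By It\^o's formula and \eqref{eq:eps}, for all controls,
\[
\Big|J^{Y,Z}_{t_k,t_{k+1}}\varphi(x)-\varphi(x)-E\int_{t_k}^{t_{k+1}}\cH^{Y(s),Z(s)}\varphi(t_k,x)\,ds\Big|\le C\eps h.
\]
In the integral only the controls vary. Optimizing over them and using \eqref{eq:suff}, we find that both $S_k^+\varphi(x)$ and $S_k^-\varphi(x)$ lie within $C\eps h$ of $\varphi(x)+h_kH^+[\varphi](t_k,x)$.

Next, $\|e_\psi\|\le r^2/\eps$, so Chebyshev's inequality gives
\[
|E\,e_\psi(X(t_{k+1}))-e_\psi(x)|\le\osc_{B(x,R)}e_\psi+\frac{2r^2}\eps\cdot\frac{Ch}{R^2}\le\osc_{B(x,R)}e_\psi+C\eps h
\]
for all controls. Hence $|S_k^\pm\psi(x)-S_k^\pm\varphi(x)-e_\psi(x)|$ has the same bound, and the lemma follows.
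\end{proof}

Where the oscillation is large, some partial derivative is far from every affine function.

\begin{lem}\label{lem:rough}
Let $\psi\in\cK$ and $\osc_{B(\xi,3R)}e_\psi>\eps h$. Then there is $i\in\{1,\dots,d\}$ such that
\[
\fint_{B(\xi,5R)}|\partial_i\psi-\ell|\,dx\ge c\,\eps^{4d}\sqrt h\qquad\text{for every affine function }\ell.
\]
\end{lem}

\begin{proof}
Choose $x,x'\in B(\xi,3R)$ with $e_\psi(x')-e_\psi(x)>\eps h$, and let $a=\eps\sqrt h/4\le R$. The gradient of $e_\psi$ is Lipschitz with constant $4/\eps$. So the mean of $e_\psi$ over a ball of radius $a$ differs from its value at the centre by at most $2a^2/\eps=\eps h/8$. With $\mathbf n=(x'-x)/|x'-x|$ we obtain
\begin{align*}
\tfrac34\eps h&\le\fint_{B(x',a)}e_\psi-\fint_{B(x,a)}e_\psi\\
&\le\int_0^{|x'-x|}\Big(\fint_{B(x+s\mathbf n,a)}|De_\psi|\Big)ds\le Ca^{1-d}\int_{B(\xi,4R)}|De_\psi|.
\end{align*}
The last step holds because a given point lies in $B(x+s\mathbf n,a)$ only for $s$ in an interval of length at most $2a$. Thus $\int_{B(\xi,4R)}|\partial_ie_\psi|\ge c\,\eps^dh^{(d+1)/2}$ for some $i$.

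For affine $\ell$ we have $\partial_ie_\psi=(\partial_i\psi-\ell)-(\partial_i\psi-\ell)*\rho_r$. Since $r\le R$,
\[
\int_{B(\xi,4R)}|\partial_ie_\psi|\le2\int_{B(\xi,5R)}|\partial_i\psi-\ell|.
\]
It remains to divide by $R^d=\eps^{-3d}h^{d/2}$.
\end{proof}

\subsection{A path of regularized recursions}
For bounded $\psi:\R^d\to\R$ and $a>0$ define
\[
\mathsf C^a\psi(x)=\sup_\Lambda E\big[\psi(x+\Lambda)-\tfrac a2|\Lambda|^2\big],\qquad
\mathsf C_a\psi(x)=\inf_\Lambda E\big[\psi(x+\Lambda)+\tfrac a2|\Lambda|^2\big].
\]
Here $\Lambda$ runs over the random vectors with mean zero and finitely many values. Set $\Pi_{a,a'}=\mathsf C_a\mathsf C^{a'}$. Below, $D^2w\ge-aI$ means that $w+\frac a2|x|^2$ is convex, and $D^2w\le aI$ means that $w-\frac a2|x|^2$ is concave.

\begin{lem}\label{lem:LL}
The operator $\Pi=\Pi_{a,a'}$ commutes with translations. For bounded $\psi,\hat\psi,w$ it has the following properties.
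\begin{itemize}
\item[a.)] $\|\Pi\psi\|\le\|\psi\|$, and $\Pi\psi$ has a Lipschitz gradient with constant $\max(a,a')$.
\item[b.)] If $w\le\psi$ and $D^2w\ge-aI$, then $w\le\Pi\psi$. If $w\ge\psi$ and $D^2w\le a'I$, then $w\ge\Pi\psi$.
\item[c.)] If $\hat\psi\le\psi+P$ for a polynomial $P$ with $D^2P=\kappa I$ and $0\le\kappa<a$, then
\[
\Pi_{a-\kappa,a'+\kappa}\hat\psi\le\Pi_{a,a'}\psi+P.
\]
\end{itemize}
\end{lem}

\begin{proof}
Both factors of $\Pi$ are monotone and commute with translations, and
\[
\inf\psi\le\mathsf C_a\psi\le\psi\le\mathsf C^{a'}\psi\le\sup\psi.
\]
Moreover $\mathsf C_a\psi+\frac a2|x|^2$ is the convex envelope of $\psi+\frac a2|x|^2$, and $\mathsf C^{a'}\psi-\frac{a'}2|x|^2$ is the concave envelope of $\psi-\frac{a'}2|x|^2$. Hence $D^2\Pi\psi\ge-aI$ and $D^2\mathsf C^{a'}\psi\le a'I$. The second bound is preserved by translations, averages and infima, so $D^2\Pi\psi\le a'I$. This proves a.).

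In the first case of b.) we have $\Pi\psi\ge\mathsf C_aw=w$, and in the second $\Pi\psi\le\mathsf C^{a'}w=w$.

For c.), the identity $EP(x+\Lambda)=P(x)+\frac\kappa2E|\Lambda|^2$ gives $\mathsf C^{a'+\kappa}\hat\psi\le\mathsf C^{a'}\psi+P$. Using it once more in the definition of $\mathsf C_{a-\kappa}$ gives the claim.
\end{proof}

Let $\kappa_k=\eps(1+T-t_k)$, so that $\eps\le\kappa_k\le1/(2\eps)$, and let $A\psi(x)=\fint_{B(x,6R)}\psi$. For $\theta\in[0,1]$ define
\[
\Pi_k^\theta=\Pi_{\frac1\eps-\theta\kappa_k,\ \frac1\eps+\theta\kappa_k},\qquad
\Sigma_k^\theta=(1-\eps^8)\big(\theta S_k^++(1-\theta)S_k^-\big)+\eps^8A,
\]
and
\begin{equation}\label{eq:path}
u_n^\theta=\Pi_n^\theta g,\qquad u_k^\theta=\Pi_k^\theta\Sigma_k^\theta u_{k+1}^\theta\quad(0\le k<n).
\end{equation}
By induction $\|u_k^\theta\|\le K(1+T-t_k)$, and $u_k^\theta\in\cK$ by Lemma \ref{lem:LL}\,a.). We first compare the ends of this path with $V_\pi^\pm$.

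\begin{lem}\label{lem:ends}
$V_\pi^+(t,\cdot)\le u_0^1+C\eps$ and $V_\pi^-(t,\cdot)\ge u_0^0-C\eps$.
\end{lem}

\begin{proof}
For $\psi\in\cK$ we have $\|A\psi-\psi\|\le36R^2/\eps$. Since $\eps^8R^2=\eps^2h$, Lemma \ref{lem:step}\,b.) yields
\begin{equation}\label{eq:cheap}
\|\Sigma_k^1\psi-S_k^+\psi\|+\|\Sigma_k^0\psi-S_k^-\psi\|\le C\eps h.
\end{equation}
Let $a_k=(4\eps)^{-1}e^{-C_0t_k}$ and
\[
w_k(x)=\sup_{x'}\big\{V_\pi^+(t_k,x')-a_k|x'-x|^2\big\}.
\]
Then $w_k\in W^{1,\infty}$, $w_k\ge V_\pi^+(t_k,\cdot)$ and $w_n\le g+C\eps$. Also
\[
D^2w_k\ge-\tfrac1{2\eps}I\ge-\big(\tfrac1\eps-\kappa_k\big)I.
\]
Lemma \ref{lem:step}\,d.), applied with $\hat\psi=V_\pi^+(t_{k+1},\cdot)$, $\psi=w_{k+1}$ and $a=a_{k+1}$, gives
\[
w_k\le S_k^+w_{k+1}+C\eps h.
\]
Put $d_k=\sup(w_k-u_k^1)$. By monotonicity and \eqref{eq:cheap},
\[
w_k\le\Sigma_k^1u_{k+1}^1+d_{k+1}+C\eps h.
\]
Lemma \ref{lem:LL}\,b.) turns this into $d_k\le d_{k+1}+C\eps h$, and it also gives $d_n\le C\eps$. Hence $d_0\le C\eps$, which proves the first inequality.

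For the second, take $w_k(x')=\inf_x\{V_\pi^-(t_k,x)+a_k|x'-x|^2\}$. Now $w_n\ge g-C\eps$, $D^2w_k\le\frac1{2\eps}I$ and $w_k\ge S_k^-w_{k+1}-C\eps h$. The same induction applies to $\sup(u_k^0-w_k)$, using the second half of Lemma \ref{lem:LL}\,b.).
\end{proof}

\subsection{Counting translations and tilts}
The following estimate is the core of the proof.

\begin{thm}\label{thm:key}
Let $0<\delta\le h/d$ and $0\le\theta\le1-\delta$. Then $u_0^{\theta+\delta}\le u_0^\theta+C\eps\delta$ on $\R^d$.
\end{thm}

\begin{proof}
The assumptions and constants are unaffected by a shift of the origin, so it is enough to prove the inequality at $x=0$. Write $u_k=u_k^\theta$ and $\hat u_k=u_k^{\theta+\delta}$. For $(p,q)$ in
\[
\cP=[-\eps,\eps]^d\times[-\eps^2,\eps^2]^d
\]
let $P_k(x)=p\cdot x+\frac{\kappa_k}2|x|^2$ and
\[
\mu_k(p,q)=\sup_{x\in\R^d}\Big\{\frac{\hat u_k(x)-u_k(x+\delta q)}\delta-P_k(x)\Big\}.
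\]
The function $\mu_k$ is finite and continuous on $\cP$. Note that $|\delta q|\le h\le R$.

The dependence of $\Pi_k^\theta$ on $\theta$ was chosen so that Lemma \ref{lem:LL}\,c.) applies with $\kappa=\delta\kappa_k$. For bounded $F,\hat F$ it gives
\begin{align}\label{eq:commute}
&\sup_x\Big\{\frac{\Pi_k^{\theta+\delta}\hat F(x)-\Pi_k^\theta F(x+\delta q)}\delta-P_k(x)\Big\}\\
&\qquad\le\sup_x\Big\{\frac{\hat F(x)-F(x+\delta q)}\delta-P_k(x)\Big\}.\nonumber
\end{align}
In particular, taking $F=\hat F=g$,
\begin{equation}\label{eq:terminal}
\mu_n(p,q)\le K|q|+\frac{|p|^2}{2\eps}\le C\eps.
\end{equation}

\medskip\noindent\textbf{Step 1. One time step.}
Fix $k<n$ and put $\psi=u_{k+1}\in\cK$. By the definition of $\mu_{k+1}$, the function
\begin{equation}\label{eq:gap}
G_{p,q}(x)=\mu_{k+1}(p,q)+P_{k+1}(x)+\frac{\psi(x+\delta q)-\hat u_{k+1}(x)}\delta
\end{equation}
is nonnegative. Thus $\hat u_{k+1}\le\psi(\cdot+\delta q)+\delta(\mu_{k+1}+P_{k+1})$. Since $|p|+\kappa_{k+1}+|q|/\eps\le C\eps$, parts a.) and c.) of Lemma \ref{lem:step} give
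\[
S_k^\pm\hat u_{k+1}(x)\le S_k^\pm\psi(x+\delta q)+\delta\big[\mu_{k+1}+P_{k+1}(x)+C\eps h(1+|x|)\big].
\]
For the linear operator $A$ we use \eqref{eq:gap} and keep the term $G_{p,q}$:
\[
A\hat u_{k+1}(x)\le A\psi(x+\delta q)+\delta\big[\mu_{k+1}+P_{k+1}(x)+C\eps R^2-AG_{p,q}(x)\big].
\]
Let $\Theta=|S_k^+\psi-S_k^-\psi|$, so that $\Sigma_k^{\theta+\delta}\psi\le\Sigma_k^\theta\psi+\delta\Theta$. We combine these inequalities, using
\[
P_k-P_{k+1}\ge\tfrac12\eps h|x|^2,\qquad C|x|\le\tfrac14|x|^2+C^2,\qquad\eps^8R^2\le h.
\]
The result is
\[
\frac{\Sigma_k^{\theta+\delta}\hat u_{k+1}(x)-\Sigma_k^\theta\psi(x+\delta q)}\delta-P_k(x)\le\mu_{k+1}+C\eps h+\Phi_{p,q}(x),
\]
where
\[
\Phi_{p,q}(x)=\Theta(x+\delta q)-\eps^8AG_{p,q}(x)-\tfrac14\eps h|x|^2.
\]
By \eqref{eq:path} and \eqref{eq:commute},
\begin{equation}\label{eq:onestep}
\mu_k(p,q)\le\mu_{k+1}(p,q)+C\eps h+\sup_x\Phi_{p,q}(x).
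\end{equation}

\medskip\noindent\textbf{Step 2. Bad parameters.}
By Lemma \ref{lem:step}\,b.) and Lemma \ref{lem:consist}, there is $C_1\ge1$ such that
\[
\Theta\le C_1h/\eps\ \text{ everywhere},\qquad\Theta(x)\le C_1\eps h\ \text{ if }\osc_{B(x,R)}e_\psi\le\eps h.
\]
In particular $\sup\Phi_{p,q}\le C_1h/\eps$ for every $(p,q)$. Call $(p,q)$ \emph{bad} if $\Phi_{p,q}(x)>C_1\eps h$ for some $x$. Both terms subtracted in $\Phi_{p,q}$ are nonnegative, so at such a point
\[
|x|\le\frac{2\sqrt{C_1}}\eps,\qquad AG_{p,q}(x)\le C_1h\eps^{-9},\qquad\osc_{B(x+\delta q,R)}e_\psi>\eps h.
\]
Cover $\{|x|\le2\sqrt{C_1}/\eps\}$ by at most $C(\eps R)^{-d}$ balls $B(\xi,R)$, chosen independently of $(p,q)$. Call a centre $\xi$ \emph{rough} if $\osc_{B(\xi,3R)}e_\psi>\eps h$. If $x\in B(\xi,R)$, then
\[
B(x+\delta q,R)\subset B(\xi,3R)\qquad\text{and}\qquad B(\xi,5R)\subset B(x,6R).
\]
Since $G_{p,q}\ge0$, every bad parameter belongs, for some rough $\xi$, to the compact set
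\[
\cP_\xi=\Big\{(p,q)\in\cP:\ \fint_{B(\xi,5R)}G_{p,q}\le(6/5)^dC_1h\eps^{-9}\Big\}.
\]

\medskip\noindent\textbf{Step 3. The measure of $\cP_\xi$.}
Let $\xi$ be rough, and let $i$ be the index supplied by Lemma \ref{lem:rough}. Take $(p,q)$ and $(p',q')$ in $\cP_\xi$. In the difference $G_{p,q}-G_{p',q'}$, the function $\hat u_{k+1}$ and the quadratic part of $P_{k+1}$ cancel. Moreover
\[
\Big|\frac{\psi(x+\delta q)-\psi(x+\delta q')}\delta-(q-q')\cdot D\psi(x)\Big|\le\frac\delta\eps\big(|q|^2+|q'|^2\big)\le2h.
\]
Because $|G_{p,q}-G_{p',q'}|\le G_{p,q}+G_{p',q'}$, there is a real number $\ell_0$ with
\begin{equation}\label{eq:pair}
\fint_{B(\xi,5R)}\big|(q-q')\cdot D\psi(x)+(p-p')\cdot x+\ell_0\big|\,dx\le Ch\eps^{-9}.
\end{equation}

We use this in two ways. First, if $q=q'$, the left side is at least $cR|p-p'|$. As $h=\eps^6R^2$, each section of $\cP_\xi$ at fixed $q$ has diameter at most $CR\eps^{-3}$. It thus occupies a proportion at most $C(R\eps^{-4})^d$ of $[-\eps,\eps]^d$.

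Second, suppose that $q$ and $q'$ differ only in the $i$-th coordinate, while $p$ and $p'$ are arbitrary. By Lemma \ref{lem:rough} the left side of \eqref{eq:pair} is at least $c\,\eps^{4d}\sqrt h\,|q-q'|$. Hence
\[
|q-q'|\le C\sqrt h\,\eps^{-4d-9}.
\]
By Fubini's theorem, the projection of $\cP_\xi$ to the $q$-variables occupies a proportion at most $C\sqrt h\,\eps^{-4d-11}$ of $[-\eps^2,\eps^2]^d$.

Multiplying the two proportions and summing over the rough centres, we obtain
\begin{align}\label{eq:count}
\frac1{|\cP|}\Big|\bigcup_{\xi\text{ rough}}\cP_\xi\Big|&\le C(\eps R)^{-d}\,(R\eps^{-4})^d\,\sqrt h\,\eps^{-4d-11}\\
&=C\sqrt h\,\eps^{-9d-11}\le C\eps^2,\nonumber
\end{align}
where the last inequality is \eqref{eq:eps}.

\medskip\noindent\textbf{Step 4. Averaging.}
The supremum in \eqref{eq:onestep} is at most $C_1h/\eps$ on the union in \eqref{eq:count}, and at most $C_1\eps h$ outside it. Therefore
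\[
\fint_{\cP}\mu_k\le\fint_{\cP}\mu_{k+1}+C\eps h.
\]
Summing over $k$ and using \eqref{eq:terminal} gives $\fint_{\cP}\mu_0\le C\eps$. On the other hand, take $x=0$ in the definition of $\mu_0$. Since $\|Du_0\||q|\le C\eps$,
\[
\frac{\hat u_0(0)-u_0(0)}\delta\le\mu_0(p,q)+C\eps\qquad\text{for all }(p,q)\in\cP.
\]
Averaging over $\cP$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\delta\le h/d$ with $1/\delta$ an integer. Summing Theorem \ref{thm:key} over $\theta=0,\delta,\dots,1-\delta$ gives $u_0^1\le u_0^0+C\eps$. By Lemma \ref{lem:ends},
\[
V_\pi^+(t,\cdot)\le V_\pi^-(t,\cdot)+C\eps,
\]
and $\eps\le\cE(h)$. The other two inequalities are in Lemma \ref{lem:game}\,b.).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:feedback}]
Apply Lemma \ref{lem:game}\,a.) to the given partition with $\zeta=\cE(\|\pi\|)$, and use Theorem \ref{thm:main}. Under the Isaacs condition, let $\cR$ be the set of constant maps. Then $\beta$ has the stated form. Lemma \ref{lem:game}\,b.) and Theorem \ref{thm:main} give $|U-V|\le C\cE(\|\pi\|)$ for every $\pi$, so $U=V$.
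\end{proof}

\section{Proof of the error estimate for monotone schemes}

Once $y$ or $\varrho$ is frozen, only one player remains, and Krylov's method of shaking the coefficients \cite{K99,K00} is available. In this section $\omega(h)\le K\sqrt h$, and constants may depend on $L$.

\begin{lem}\label{lem:shake}
Let $0<\tau\le T$, $\psi\in W^{1,\infty}$, $\zeta\in(0,1]$ and $y\in\cY$. There is $\varphi\in C_b^\infty([0,\tau]\times\R^d)$ such that
\[
\varphi_t+H^+[\varphi]\le0,\qquad\sup_{s\le\tau}\|\varphi(s,\cdot)-S^y_{s,\tau}\psi\|\le C\zeta,\qquad\|\varphi\|_{(L)}\le C\zeta^{1-L}.
\]
For $\varrho\in\cR$ the same holds with $S^\varrho$ in place of $S^y$ and with $\varphi_t+H^+[\varphi]\ge0$. Here $C$ depends also on a bound for $|\psi|_1$.
\end{lem}

\begin{proof}
Extend the coefficients to all times by their values at $0$ and $T$. Consider the maximization problem with controls
\[
(z,\xi_0,\xi)\in\cZ\times[0,\zeta^2]\times\overline{B(0,\zeta)},
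\]
with coefficients evaluated at $(s-\xi_0,x-\xi;y,z)$, and with terminal cost $\psi$ at time $\tau+\zeta^2$. Let $\tilde v$ be its value.

The coefficients have been changed by at most $C\zeta$, in $L^2(\nu)$ in the case of $\eta$. Gronwall's inequality and Lemma \ref{lem:moments} therefore give
\[
\|\tilde v(s,\cdot)-S^y_{s,\tau}\psi\|\le C\zeta\qquad\text{for }s\le\tau.
\]
By Lemma \ref{lem:moments} and the dynamic programming principle, Lemma \ref{lem:dpp}\,b.), the function $\tilde v$ is bounded, Lipschitz in $x$ and $\frac12$-H\"older in time, with constants $C$.

Let $X$ solve \eqref{eq:sde} from $(s,x)$ with the constant controls $(y,z)$. Under the constant control $(z,\xi_0,\xi)$, the new state started from $(s+\xi_0,x+\xi)$ has the law of $X(\cdot-\xi_0)+\xi$. So for $s<s'\le\tau$, Lemma \ref{lem:dpp}\,b.) gives
\begin{equation}\label{eq:shake}
\tilde v(s+\xi_0,x+\xi)\ge J^{y,z}_{s,s'}\big[\tilde v(s'+\xi_0,\cdot+\xi)\big](x).
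\end{equation}
Let $\varphi(s,x)$ be the average of the left side against a parabolically scaled mollifier supported in $(0,\zeta^2)\times B(0,\zeta)$. The two bounds on $\varphi$ follow from the properties of $\tilde v$.

The map $J^{y,z}_{s,s'}$ is affine, so averaging \eqref{eq:shake} gives $\varphi(s,\cdot)\ge J^{y,z}_{s,s'}\varphi(s',\cdot)$. Apply It\^o's formula and let $s'\downarrow s$. This yields $\varphi_t+\cH^{y,z}\varphi\le0$ for every $z$. Finally, $H^+[\varphi]\le\sup_z\cH^{y,z}\varphi$.

For $\varrho$ we treat in the same way the minimization problem with coefficients evaluated at $(y,\varrho(y))$. We obtain $\varphi_t+\cH^{y,\varrho(y)}\varphi\ge0$ for every $y$, and $H^+[\varphi]\ge\inf_y\cH^{y,\varrho(y)}\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scheme}]
Write $v(s_j)=v_j$, and put
\[
h=\lambda^{1/(L-1+L\gamma)}\in[\lambda,1],\qquad\zeta=h^{1+\gamma}.
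\]
Then $\zeta/h=\lambda\zeta^{1-L}=h^\gamma$. Fix a grid time $t<T$. Choose a partition $\pi$ of $[t,T]$ made of grid times, with $\|\pi\|\le3h$ and with $n\le1+T/h$ intervals. Let
\[
d_k=\sup_{\cG}\big(v(t_k)-V_\pi^+(t_k,\cdot)\big),\qquad\text{so that }d_n=0.
\]

Given $k<n$ and $y\in\cY$, take $\varphi$ from Lemma \ref{lem:shake} with $\tau=t_{k+1}$ and $\psi=V_\pi^+(t_{k+1},\cdot)$. By (B.2),
\[
\cD_j[\varphi(s_j,\cdot),\varphi(s_{j+1},\cdot)]\le Ch^\gamma\qquad\text{whenever }s_{j+1}\le t_{k+1}.
\]
Applying (B.1) at each grid step in $[t_k,t_{k+1}]$, we find
\[
v(t_k)\le S^y_{t_k,t_{k+1}}\psi+d_{k+1}+C\zeta+C(t_{k+1}-t_k)h^\gamma\qquad\text{on }\cG.
\]
The constant does not depend on $y$. Taking the infimum over $y$ gives $d_k\le d_{k+1}+Ch^{1+\gamma}$, and hence $d_0\le Ch^\gamma$.

The second half of Lemma \ref{lem:shake}, with a supremum over $\varrho$, gives in the same way $V_\pi^-(t,\cdot)-v(t)\le Ch^\gamma$ on $\cG$. Since $\cE(3h)\le Ch^\gamma$, Theorem \ref{thm:main} now shows that $|v(t)-V(t,\cdot)|\le Ch^\gamma$ on $\cG$.
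\end{proof}

\appendix
\section{Proofs of the auxiliary lemmas}

\begin{proof}[Proof of Lemma \ref{lem:moments}]
The stochastic integrals in \eqref{eq:sde} are square integrable martingales. The bounds on $X^x-x$ follow from the It\^o isometry and the boundedness of the coefficients. The isometry and the Lipschitz bounds give
\[
E|\Xi(s)|^2\le C\int_t^s\big(|x'-x|^2+E|\Xi(s')|^2\big)\,ds',
\]
and Gronwall's inequality yields the bound on $E|\Xi(s)|^2$. Only the drift contributes to $E\,\Xi(s)$, so
\[
|E\,\Xi(s)|\le K\int_t^sE|X^{x'}(s')-X^x(s')|\,ds'\le C(s-t)|x'-x|.
\]
Consequently $E|X^{x'}(s)-X^x(s)|^2\le e^{C(s-t)}|x'-x|^2$.

If $\psi$ has Lipschitz constant $l$, then $J^{Y,Z}_{t,\tau}\psi$ thus has Lipschitz constant at most $e^{C(\tau-t)}(l+K(\tau-t))$. Its supremum norm is at most $\|\psi\|+K(\tau-t)$. These bounds pass to suprema and infima over controls, and they can be iterated along $\pi$.
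\end{proof}

Consider now a one-player problem with a compact metric control set and Borel coefficients satisfying the bounds in (A.2). Let $Q_{t,\tau}\psi$ be the supremum of the pay-offs on $[t,\tau]$ with terminal cost $\psi\in W^{1,\infty}$. Lemma \ref{lem:moments} applies to this problem, since its proof uses only those bounds and (A.3).

We use the following property of the canonical space, from \cite[Lemmas 3.1 and 3.2 and the discussion between them]{B}. The space $\Omega_t$ is the product of the space of noise paths on $[t,s]$ and $\Omega_s$. For almost every fixed first coordinate, a predictable control becomes a version of an admissible control on $\Omega_s$, and the state becomes the corresponding solution started from $(s,X(s))$. Continuity in the control variable plays no part in this.

\begin{lem}\label{lem:dpp}
Let $t\le s\le\tau$ and $\psi\in W^{1,\infty}$.
\begin{itemize}
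\item[a.)] If an adapted process $X$ on $\Omega_t$ solves the state equation on $[s,\tau]$ with a predictable control, then
\[
E\Big[\int_s^\tau f\,ds'+\psi(X(\tau))\,\Big|\,\mathcal F_{t,s}\Big]\le Q_{s,\tau}\psi(X(s))\quad\text{a.s.}
\]
\item[b.)] $Q_{t,\tau}\psi=Q_{t,s}Q_{s,\tau}\psi$.
\end{itemize}
The same holds for minimization problems, with the inequality reversed.
\end{lem}

\begin{proof}
By the property just recalled, the conditional expectation is the pay-off of an admissible control started from $(s,X(s))$. This gives a.) and the inequality $\le$ in b.).

For the converse let $\zeta>0$. The pay-offs on $[s,\tau]$ are Lipschitz in the initial state, uniformly in the control. Hence there is a countable Borel partition of $\R^d$ such that on each cell a single control on $\Omega_s$ is $\zeta$-optimal. Continue an arbitrary control on $[t,s]$ by the control of the cell that contains $X(s)$. The result is predictable, and conditioning at time $s$ gives $Q_{t,\tau}\psi\ge Q_{t,s}Q_{s,\tau}\psi-\zeta$.
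\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:game}]
a.) The functions $S^y_{t_k,t_{k+1}}V_\pi^+(t_{k+1},\cdot)$ are Lipschitz uniformly in $y$. We can therefore choose $\mathbf y_k$, constant on small Borel cells, so that $\mathbf y_k(x)$ attains the infimum defining $V_\pi^+(t_k,x)$ up to $\zeta/n$. Apply Lemma \ref{lem:dpp}\,a.) on each of the countably many events $\{\mathbf y_k(X(t_k))=y\}$. This gives
\[
E\Big[\int_{t_k}^{t_{k+1}}f\,ds+V_\pi^+(t_{k+1},X(t_{k+1}))\Big]\le E\,V_\pi^+(t_k,X(t_k))+\frac\zeta n.
\]
Summing over $k$ proves the first inequality. The second is proved in the same way with $S^\varrho$ and $V_\pi^-$.

b.) Let $\alpha,\beta$ be the feedbacks from a.). Pathwise uniqueness shows that $\alpha\in\Gamma(t)$ and $\beta\in\Delta(t)$. Hence $V\ge V_\pi^--\zeta$ and $U\le V_\pi^++\zeta$.

Moreover $\alpha$ acts with a delay: if $Z\approx\tilde Z$ on $[t,t_k]$, then $\alpha[Z]\approx\alpha[\tilde Z]$ on $[t,t_{k+1}]$. Let $\beta'\in\Delta(t)$ be arbitrary. As in \cite{FS,B}, start from any $Y^0\in M(t)$ and put $Y^{j+1}=\alpha[\beta'[Y^j]]$. By induction $Y^{j+1}\approx Y^j$ on $[t,t_j]$. With $Z=\beta'[Y^n]$ we thus have $Y^n\approx\alpha[Z]$ on $[t,T]$, and
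\[
J(t,x;Y^n,\beta'[Y^n])=J(t,x;\alpha[Z],Z)\le V_\pi^+(t,x)+\zeta.
\]
Therefore $V\le V_\pi^++\zeta$. If $\cR$ consists of constant maps, then $\beta$ also acts with a delay, and the symmetric argument gives $U\ge V_\pi^--\zeta$. Now let $\zeta\downarrow0$.

c.) For $t'<s<\tau$ and every $y$, monotonicity and Lemma \ref{lem:dpp}\,b.) give
\[
S^+_{t',s}S^+_{s,\tau}\psi\le S^y_{t',s}S^y_{s,\tau}\psi=S^y_{t',\tau}\psi.
\]
Hence $S^+_{t',s}S^+_{s,\tau}\psi\le S^+_{t',\tau}\psi$. Likewise $S^-_{t',s}S^-_{s,\tau}\psi\ge S^-_{t',\tau}\psi$. The claim follows by deleting the points of $\pi\setminus\pi'$ one at a time.
\end{proof}

\end{document}
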